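\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,textwidth=158mm,textheight=238mm,centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Harm}{\mathcal H}
\newcommand{\T}{\mathcal T}
\newcommand{\quot}{\backslash}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\QI}{QI}
\DeclareMathOperator{\Tr}{Tr}

\title[Quasi-isometries to convex domains]{Teichm\"uller space is not quasi-isometric to a convex domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

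\begin{document}

\begin{abstract}
We prove that a Teichm\"uller space of complex dimension at least two is not quasi-isometric to any convex domain with its Kobayashi distance. This is a large-scale form of Siu's conjecture. We first show that a quasi-isometry from a domain with a finite-volume quotient of Poincar\'e type to a convex domain carries the thick part to a set on which holomorphic functions can be sampled. Rescaling along this set produces a one-parameter group of quasi-isometries. As a second application, a Bers--Griffiths domain in $\C^2$ with open base and open fibers is quasi-isometric to a convex domain only if it is biholomorphic to the bidisk.
\end{abstract}
\maketitle

\section{Introduction}

In 1991, Siu~\cite{Siu91} conjectured that a Teichm\"uller space of complex dimension at least two is not biholomorphic to a bounded convex domain. Markovic~\cite{Mar18} proved this for closed surfaces by separating the Carath\'eodory and Kobayashi metrics; see~\cite{GM20} for the remaining cases. Kuai--Liu--Wu~\cite{KLW} obtained another proof by extending Frankel's theorem~\cite{Fra89}: they showed that a bounded convex domain with a finite-volume quotient is symmetric. Obstructions to local convexity of a bounded realization are given in~\cite{GS20,LPW26,Loc26}.

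These results concern biholomorphic realizations. Our first theorem shows that the obstruction is already visible in the large-scale geometry. We write $\T_{g,m}$ for the Teichm\"uller space of surfaces of genus $g$ with $m$ punctures. All domains carry the Kobayashi pseudodistance, which on $\T_{g,m}$ is the Teichm\"uller distance.

\begin{mainthm}\label{thm:teich}
If $3g-3+m\ge2$, then $\T_{g,m}$ is not quasi-isometric to any convex domain in any $\C^n$.
\end{mainthm}

The convex domain may be unbounded, and nothing is assumed about its boundary or its automorphisms. The restriction on the dimension is necessary, since a one-dimensional Teichm\"uller space is a disk.

\begin{rem*}
Eskin--Masur--Rafi~\cite{EMR18} and Bowditch~\cite{Bow16} proved that every quasi-isometry of $\T_{g,m}$ is close to an isometry. Also, every convex domain has a rescaling limit with a one-parameter group of translations. These two facts do not by themselves give Theorem~\ref{thm:teich}. The rescaling may take place in the thin part of $\T_{g,m}$, where the limits do have such groups. The difficulty is to locate the thick part inside the convex domain, using a map that is neither holomorphic nor equivariant.
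\end{rem*}

We solve this problem for a larger class of domains. A bounded domain $U\subset\C^n$ is \emph{holomorphic homogeneous regular} (HHR) if there is $a>0$ such that each point is sent to $0$ by a holomorphic embedding of $U$ into the unit ball whose image contains the ball of radius $a$~\cite{LSY04,Yeu09}. It is \emph{uniformly contractible} if for each $r$ there is $r'$ such that every $r$-ball contracts inside the concentric $r'$-ball.

Let $\Gamma<\Aut(U)$ be discrete and virtually torsion-free. We say that $\Gamma\quot U$ is \emph{of Poincar\'e type} if the following two conditions hold. First, $\Gamma\quot U=\overline M\setminus D$ for a compact complex orbifold $\overline M$ and a normal crossing divisor $D$. Second, near the center of each orbifold chart in which $D=\{z_1\cdots z_k=0\}$, the Kobayashi metric is bi-Lipschitz to
\begin{equation}\label{eq:model}
 \sum_{i\le k}\frac{|dz_i|^2}{|z_i|^2\log^2|z_i|}+\sum_{i>k}|dz_i|^2 .
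\end{equation}
Such a quotient has finite volume. Moduli spaces of curves are examples. For HHR domains, the second condition is automatic when $\overline M$ is smooth, $D$ has simple normal crossings, and $K_{\overline M}+D$ is ample~\cite{Kob84,Yeu09}.

Let $\QI(U)$ denote the group of quasi-isometries of $U$ modulo bounded distance. Our second main result is the following.

\begin{mainthm}\label{thm:general}
Let $U\subset\C^n$ be a uniformly contractible HHR domain with a quotient $M=\Gamma\quot U$ of Poincar\'e type. Suppose that $U$ is quasi-isometric to a convex domain.
\begin{enumerate}
\item Then $U$ is quasi-isometric to a convex domain that contains a real affine line but no complex affine line. The translations along this line embed $\R$ in $\QI(U)$.
\item Suppose also that $\Gamma$ is torsion-free, that $M$ has the homotopy type of a finite $n$-dimensional complex, and that $n$ branches of $D$ meet at some point. Then $U$ is quasi-isometric to $\D\times Y$ for a complete Riemannian manifold $Y$ of dimension $2n-2$.
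\end{enumerate}
\end{mainthm}

Part (1) is a quasi-isometric counterpart of \cite[Corollary~7.6]{KLW}, which produces a one-parameter group of automorphisms. The homotopy hypothesis in (2) holds when $M$ is affine.

For Bers--Griffiths domains we recover the complex structure itself. Let $M\to C$ be a smooth algebraic family of finite-type hyperbolic curves over a finite-type hyperbolic curve, as in \cite[Section~8]{KLW}. The universal cover of $M$ is a two-dimensional \emph{Bers--Griffiths domain}.

\begin{mainthm}\label{thm:griffiths}
Let $U$ be a two-dimensional Bers--Griffiths domain whose base curve and fiber curves are noncompact. If $U$ is quasi-isometric to a convex domain, then $U$ is biholomorphic to $\D\times\D$.
\end{mainthm}

We do not know whether every domain in Theorem~\ref{thm:general} is symmetric. For compact quotients our method gives only part (1).

\subsection*{Methods}
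Let $f:U\to\Omega$ be a quasi-isometry to a convex domain, and let $\Theta$ be a neighborhood of the image of the thick part. The main estimate is
\begin{equation}\label{eq:sampling}
 \|h\|_{L^2(\Omega)}\le C\|h\|_{L^2(\Omega\setminus B(z_0,R))}+e^{CR}\|h\|_{L^2(\Theta)}
\end{equation}
for square-integrable holomorphic $h$ and large $R$. After smoothing $f$, we pull back $h\,dz_1\wedge\dots\wedge dz_n$ to a closed $L^2$ form on $U$. Its harmonic part controls $h$, because $f$ has degree $\pm1$. Outside a subspace of exponentially small von Neumann dimension, harmonic forms decay superexponentially in the cusps. Their pairings with closed forms can therefore be computed on the thick part. Counting von Neumann dimension by cusp volume goes back to Cheeger--Gromov~\cite{CG85}.

Inequality~\eqref{eq:sampling} forces $\Theta$ to accumulate at peak points. It replaces the finite-volume Liouville lemma of~\cite{KLW}, which needs a holomorphic action. The choice of a complex extreme point with totally real normal span, and the tangential translation at that point, are ideas of \cite[Sections~6--7]{KLW}. We give a Cauchy--Fantappi\`e proof that such a point exists, which also covers unbounded domains.

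For the product decomposition, an intersection argument shows that the resulting flow cannot preserve the thick part. It is in the spirit of Schwartz's pattern rigidity~\cite{Sch95}. It follows that $U$ is quasi-isometric to one of its own cusp limits.

\subsection*{Plan of the paper}
Section~\ref{sec:prelim} describes the cusps and collects facts about convex domains. Section~\ref{sec:sampling} proves~\eqref{eq:sampling}, and Section~\ref{sec:boundary} constructs the translations. Theorems~\ref{thm:teich} and~\ref{thm:general} are proved in Section~\ref{sec:proofs}, and Theorem~\ref{thm:griffiths} in Section~\ref{sec:griffiths}.

\section{Notation and preliminaries}\label{sec:prelim}

Until the end of the proof of Theorem~\ref{thm:general}, $U$ and $\Gamma$ satisfy its hypotheses. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{A model metric at the cusps}

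\begin{lemma}\label{lem:cusp}
There are a $\Gamma$-invariant complete Riemannian metric $g$, smooth function $\rho\ge0$ and vector field $W$ on $U$, and a number $s_0>0$, with the following properties.
\begin{enumerate}
\item The metric $g$ is bi-Lipschitz to the Kobayashi metric. It has bounded geometry: all derivatives of its curvature are bounded, and its injectivity radius is bounded below.
\item The function $\rho$ is proper on $\Gamma\quot U$, $|d\rho|\le C$, and $\Vol(\Gamma\quot\{\rho>s\})\le Ce^{-s/2}$.
\item We have $|W|\le C$ and $W\rho\le0$, with $W\rho\le-1$ on $\{\rho\ge s_0\}$. The flow $r_t$ of $W$ satisfies $\|dr_t\|\le e^{C|t|}$.
\item If $\rho(x_j)\to\infty$, a subsequence of $(U,g,x_j)$ converges smoothly to a product of $k\ge1$ hyperbolic planes and a complete manifold $Y'$.
\end{enumerate}
In (4), let $E$ be the stratum of $D$ containing the limit of the images of $x_j$. If $\overline M$ is a manifold along $E$, then $Y'$ is the universal cover of $E$, for a metric on $E$ locally bi-Lipschitz to~\eqref{eq:model}.
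\end{lemma}

\begin{proof}
In a chart with $D=\{z_1\cdots z_k=0\}$, put $y_i=-\log|z_i|$ and $\theta_i=\arg z_i$ for $i\le k$. The fields $y_i\partial_{y_i}$ and $y_i\partial_{\theta_i}$, together with the remaining real coordinate fields, form an orthonormal frame for~\eqref{eq:model} with constant structure coefficients. Let $\mathcal A$ be the algebra of functions that are bounded, together with all their iterated frame derivatives, near the center of the chart. It contains $1/y_i$ and every function that is smooth across $D$.

Choose finitely many charts on which all $y_i>1$, and a subordinate smooth partition of unity $\chi_\alpha$ on $\overline M$. Let $g_\alpha$ be the metric~\eqref{eq:model} and let $\rho_\alpha=\sum_i\log y_i$ in the chart $\alpha$. Set
\[
 g=\sum\chi_\alpha g_\alpha,\qquad \rho=\sum\chi_\alpha\rho_\alpha .
\]
A change of chart multiplies the equation of each branch by a unit, so it changes $y_i$ by a smooth function. Hence $g$ is locally bi-Lipschitz to~\eqref{eq:model}, and its frame coefficients lie in $\mathcal A$. This bounds the curvature and its derivatives. The K\"ahler--Einstein metric of an HHR domain has bounded geometry and is bi-Lipschitz to the Kobayashi metric \cite[Theorem~2]{Yeu09}. So unit $g$-balls in $U$ have volume bounded below, and~\cite{CGT82} bounds the injectivity radius. This proves (1).

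Near the center of a chart,
\[
 \rho=\sum_{i\le k}\log y_i+\sum_\alpha\chi_\alpha\Bigl(\varphi_\alpha+\sum_{i\le k}\log(1+\varphi_{\alpha i}/y_i)\Bigr),
\]
where $\varphi_\alpha,\varphi_{\alpha i}$ are smooth across $D$. The second sum lies in $\mathcal A$, and $y_1\partial_{y_1}\rho\to1$ as $y_1\to\infty$. Thus $\rho$ is proper, its gradient and Hessian are bounded, and $|d\rho|\ge c$ off a compact subset of the quotient. Since $\int^\infty y^{1/2}y^{-2}\,dy<\infty$, the function $e^{\rho/2}$ is integrable on the quotient. This gives (2). For (3), take $W=-A\nabla\rho$ with $A$ large and apply Gronwall's inequality.

For (4), bounded geometry gives a smooth complete pointed limit $U_\infty$. It is simply connected, because $U$ is uniformly contractible. The projections $U\to\overline M$ are uniformly Lipschitz, so we may assume that they converge to a map $q:U_\infty\to D$. Suppose that exactly $k$ branches pass through $q(x)$. As $y_1,\dots,y_k\to\infty$, the difference between $g$ and
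\[
 \sum_{i\le k}\frac{d\theta_i^2+dy_i^2}{y_i^2}+g_E
\]
tends to zero with all frame derivatives. Here $g_E$ is obtained from $\sum\chi_\alpha g_\alpha$ by deleting the terms of these $k$ branches and restricting to the stratum.

Therefore $U_\infty$ is, near $x$, a Riemannian product of $k$ hyperbolic planes and $(E,g_E)$, and $q$ is the last projection. In particular $k$ is constant, and $\ker dq$ is a parallel distribution. The de Rham theorem gives the global product. If $E$ has no orbifold points, then $q:Y'\to E$ is a local isometry from a complete simply connected manifold, hence a universal covering.
\end{proof}

We now replace $\Gamma$ by a torsion-free subgroup of finite index. We use the metric $g$ on $U$, fix $o\in U$, and call $N=\{\rho\le s_0\}$ the \emph{thick part}. Each sublevel set of $\rho$ lies in a bounded neighborhood of $\Gamma o$.

\subsection{Convex domains}

Every convex domain is affinely equivalent to $\C^k\times\Omega$, where $\Omega$ contains no complex affine line. The projection to $\Omega$ preserves the Kobayashi pseudodistance. We therefore assume from now on that our convex domains contain no complex affine lines.

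Write $d_\Omega$ and $k_\Omega$ for the Kobayashi distance and metric, $B(z,R)$ for a Kobayashi ball, and $I_z=\{v:k_\Omega(z;v)<1\}$. The space $(\Omega,d_\Omega)$ is proper, its balls are convex, and $I_z$ is convex and balanced. If $\delta(z;v)$ is the distance from $z$ to $\partial\Omega$ within $z+\C v$, then $k_\Omega(z;v)\ge|v|/(2\delta(z;v))$. Consequently
\begin{equation}\label{eq:indicatrix}
 z+\tfrac14I_z\subset B(z,1).
\end{equation}

We use Frankel's compactness theorem~\cite{Fra91}; see also~\cite{Zim16}. Given $z_j\in\Omega$, there are complex affine automorphisms $A_j$ with $A_jz_j=0$ such that a subsequence of $A_j\Omega$ converges in the local Hausdorff topology. The limit is a convex domain that contains $0$ and no complex affine line. The Kobayashi distances and metrics converge locally uniformly on the limit. It follows that for each $r$ there is $C_r$ with
\begin{equation}\label{eq:chord}
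 k_\Omega(z;z'-z)\le C_r\qquad\text{whenever }d_\Omega(z,z')\le r .
\end{equation}

\begin{lemma}\label{lem:smooth}
Every quasi-isometry from $U$ to a convex domain $\Omega$ is at bounded distance from a smooth map $f$ satisfying $k_\Omega(f(x);df_x\xi)\le C|\xi|$. The map $f$ has a continuous quasi-inverse $\psi$, and $\psi f$ and $f\psi$ are homotopic to the identity by homotopies with uniformly bounded tracks. In particular, $\dim_\C\Omega=n$ and $f$ is a proper map of degree $\pm1$.
\end{lemma}

\begin{proof}
Let $f_0$ be the quasi-isometry. Take a maximal $1$-separated set $\{x_i\}\subset U$ and a smooth partition of unity $\phi_i$ subordinate to the balls $B(x_i,2)$, with uniformly bounded gradients. These balls have bounded overlap. Put $f=\sum\phi_if_0(x_i)$. By convexity of Kobayashi balls, $f$ is at bounded distance from $f_0$. The derivative bound follows from~\eqref{eq:chord} and
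\[
 df_x\xi=\sum_i d\phi_i(\xi)\,\bigl(f_0(x_i)-f(x)\bigr).
\]
Triangulate $\Omega$ by simplices of diameter at most one. Define $\psi$ on the vertices by a quasi-inverse of $f$, and extend over successive skeleta using uniform contractibility. The same induction on $U\times[0,1]$ joins $\psi f$ to the identity. Straight segments join $f\psi$ to the identity. Thus $f$ is a proper homotopy equivalence, and the last assertion follows from cohomology with compact supports.
\end{proof}

\subsection{Von Neumann dimension}

Let $L^2$ denote the space of square-integrable complex $n$-forms on $U$, and write $\|\alpha\|_E$ for the $L^2$ norm on a set $E$. Let $\Harm\subset L^2$ be the space of harmonic forms and $P$ the orthogonal projection onto it. Since $g$ is complete, elements of $\Harm$ are closed and coclosed. If $\alpha\in L^2$ is closed, then $\alpha-P\alpha$ is an $L^2$ limit of differentials of compactly supported forms.

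A closed $\Gamma$-invariant subspace $\mathcal F\subset L^2$ with orthonormal basis $(e_\nu)$ has dimension
\begin{equation}\label{eq:dim}
 \dim_\Gamma\mathcal F=\int_{\Gamma\quot U}\sum_\nu|e_\nu|^2 .
\end{equation}
This is the $\Gamma$-trace of the projection onto $\mathcal F$. It is subadditive, and it does not increase on passing to the closure of the image under a bounded equivariant operator \cite[Chapter~1]{Luc02}.

\section{A sampling inequality}\label{sec:sampling}

\subsection{Harmonic forms in the cusps}

We first show that most harmonic forms decay superexponentially.

\begin{lemma}\label{lem:decay}
For each integer $s\ge1$ there is a closed $\Gamma$-invariant subspace $\Harm_s\subset\Harm$ such that
\[
 \dim_\Gamma(\Harm\ominus\Harm_s)\le Ce^{-s/4},\qquad
 \|u\|_{\{\rho>2s\}}\le e^{-s^2/8}\|u\|\quad(u\in\Harm_s).
\]
\end{lemma}

\begin{proof}
Let $\mathbf 1_j$ be the indicator function of $\{\rho>j\}$. Let $\mathcal E_j$ be the closure of $\mathbf 1_j\Harm$ in $L^2$, and let $P_j$ be the projection onto it. Each $v\in\mathcal E_j$ is harmonic on $\{\rho>j\}$. If $\rho(x)>j+1$, this set contains a ball of fixed radius about $x$, so elliptic estimates give $|v(x)|\le C\|v\|$. An orthonormal basis of $\mathcal E_j$ therefore satisfies $\sum|e_\nu(x)|^2\le C$ at such points. By Lemma~\ref{lem:cusp}(2),
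\[
 \Tr_\Gamma(P_j\mathbf 1_{j+1}P_j)=\Tr_\Gamma(\mathbf 1_{j+1}P_j\mathbf 1_{j+1})
 =\int_{\Gamma\quot\{\rho>j+1\}}\sum_\nu|e_\nu|^2\le Ce^{-j/2}.
\]
Let $\mathcal F_j\subset\mathcal E_j$ be the spectral subspace of $P_j\mathbf 1_{j+1}P_j$ for the interval $(e^{-s/4},1]$. Then $\dim_\Gamma\mathcal F_j\le Ce^{s/4-j/2}$. If $u\in\Harm$ is orthogonal to $\mathcal F_j$, then so is $\mathbf 1_ju$, and hence
\begin{equation}\label{eq:step}
 \|\mathbf 1_{j+1}u\|^2\le e^{-s/4}\|\mathbf 1_ju\|^2 .
\end{equation}
Define $\Harm_s$ as the set of $u\in\Harm$ orthogonal to $\mathcal F_s,\dots,\mathcal F_{2s-1}$. Its orthogonal complement in $\Harm$ is the closure of $\sum_jP\mathcal F_j$. Summing the dimensions gives the first assertion. Multiplying the $s$ inequalities~\eqref{eq:step} gives the second.
\end{proof}

\begin{proposition}\label{prop:closed}
There are $C$ and $R_0$ such that every smooth closed form $\alpha\in L^2$ satisfies
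\[
 \|P\alpha\|\le\|\alpha\|_{U\setminus B(o,R)}+e^{CR}\|\alpha\|_N+e^{-R}\|\alpha\|\qquad(R\ge R_0).
\]
\end{proposition}

\begin{proof}
Fix an integer $s\ge1$. Write $P\alpha=u+Q\alpha$, where $u\in\Harm_s$ and $Q$ is the projection onto $\Harm\ominus\Harm_s$.

\smallskip
\underline{The component in $\Harm_s$.}
Let $\chi$ be a smooth function of $\rho$ with values in $[0,1]$, equal to $1$ for $\rho\le2s$ and to $0$ for $\rho\ge2s+1$, with $|d\chi|\le C$. Put $t=2s+1$. By Lemma~\ref{lem:cusp}(3), $r_t$ maps the support of $\chi$ into $N$. Cartan's formula gives
\[
 \alpha=r_t^*\alpha+d\beta,\qquad \beta=-\int_0^tr_\tau^*(\iota_W\alpha)\,d\tau .
\]
The bounds on $W$ and $dr_{\pm\tau}$ show that $\beta$ and $d\beta$ are square-integrable, and that
\[
 \|\beta\|\le e^{Cs}\|\alpha\|,\qquad \|\chi\,r_t^*\alpha\|\le e^{Cs}\|\alpha\|_N .
\]
Completeness justifies integration by parts, so
\[
 \|u\|^2=\ip{\alpha}{u}=\ip{\alpha}{(1-\chi)u}+\ip{\chi\,r_t^*\alpha}{u}+\ip{\beta}{d^*(\chi u)}.
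\]
Since $d^*u=0$, we have $|d^*(\chi u)|\le|d\chi||u|$. The first and third terms thus involve $u$ only on $\{\rho>2s\}$. Lemma~\ref{lem:decay} yields
\begin{equation}\label{eq:good}
 \|u\|\le e^{Cs}\|\alpha\|_N+e^{Cs-s^2/8}\|\alpha\| .
\end{equation}

\smallskip
\underline{The complementary component.}
Let $B=B(o,R)$ with $R\ge1$. If $x$ and $\gamma x$ both lie in $B$, then $d(o,\gamma o)\le2R$. The orbit $\Gamma o$ is uniformly discrete, and volumes of balls grow at most exponentially. So every orbit meets $B$ in at most $e^{CR}$ points. For an orthonormal basis $(e_\nu)$ of $\Harm\ominus\Harm_s$, the Cauchy--Schwarz inequality and~\eqref{eq:dim} give
\[
 \|Q(\mathbf 1_B\alpha)\|^2\le\|\alpha\|^2\int_B\sum_\nu|e_\nu|^2\le Ce^{CR-s/4}\|\alpha\|^2 .
\]
Consequently
\begin{equation}\label{eq:bad}
 \|Q\alpha\|\le\|\alpha\|_{U\setminus B}+Ce^{CR-s/8}\|\alpha\| .
\end{equation}
Take $s=\lceil AR\rceil$ with $A$ a sufficiently large constant. For large $R$, the coefficients of $\|\alpha\|$ in~\eqref{eq:good} and~\eqref{eq:bad} add up to at most $e^{-R}$.
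\end{proof}

\subsection{Transfer to the convex domain}

Let $f:U\to\Omega$ be as in Lemma~\ref{lem:smooth}, and put
\[
 z_0=f(o),\qquad \Theta=\{z\in\Omega:d_\Omega(z,f(N))\le1\}.
\]
Norms of functions on $\Omega$ are taken with respect to Lebesgue measure $\lambda$.

\begin{theorem}\label{thm:sampling}
There are $C$ and $R_0$ such that~\eqref{eq:sampling} holds for all $R\ge R_0$ and all holomorphic $h\in L^2(\Omega)$.
\end{theorem}

\begin{proof}
The form $\alpha=f^*(h\,dz_1\wedge\dots\wedge dz_n)$ is smooth and closed. Let $z=f(x)$. If $v_1,\dots,v_n\in I_z$, then $I_z$ contains every sum $\sum\zeta_iv_i$ with $|\zeta_i|\le1/n$. Hence $|\det(v_1,\dots,v_n)|^2\le C\lambda(I_z)$. We combine this with the derivative bound for $f$, the submean inequality on a balanced set, and~\eqref{eq:indicatrix}:
\[
 |\alpha(x)|^2\le C|h(z)|^2\lambda(I_z)\le C\int_{B(f(x),1)}|h|^2\,d\lambda .
\]
Preimages of unit balls under $f$ have uniformly bounded diameter, and hence uniformly bounded volume. By Fubini's theorem, for each measurable $E\subset U$,
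\begin{equation}\label{eq:transfer}
 \|\alpha\|_E^2\le C\int_{\{d_\Omega(\cdot,f(E))\le1\}}|h|^2\,d\lambda .
\end{equation}
In particular $\alpha\in L^2$.

Apply the degree formula to compactly supported truncations of $|h|^2d\lambda$, and pass to the limit by dominated convergence. Since $\alpha-P\alpha$ is a limit of differentials of compactly supported forms, we obtain
\[
 2^n\|h\|_{L^2(\Omega)}^2=\Bigl|\int_U\alpha\wedge\overline\alpha\Bigr|
 =\Bigl|\int_UP\alpha\wedge\overline{P\alpha}\Bigr|\le\|P\alpha\|^2 .
\]
Choose $A\ge1$ such that $f$ maps the complement of $B(o,AR)$ outside $B(z_0,R+2)$ for large $R$. Apply Proposition~\ref{prop:closed} with radius $AR$, and estimate its three terms by~\eqref{eq:transfer}. The third is at most $Ce^{-R}\|h\|_{L^2(\Omega)}$, so it can be absorbed into the left-hand side.
\end{proof}

\section{Convex boundary points and translations}\label{sec:boundary}

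In this section $\ip{\cdot}{\cdot}$ is the real Euclidean inner product, and $\ell_\nu(z)=\sum z_j\overline{\nu_j}$. For a closed convex set $\mathcal K$ and $p\in\partial\mathcal K$, let $V_p$ be the real span of the outward normals at $p$. The point $p$ is \emph{complex extreme} if it is not the center of a nonconstant complex affine disk in $\mathcal K$.

\subsection{Finding the boundary point}

The next lemma refines \cite[Proposition~6.1]{KLW} by controlling the position of the point. The spanning condition in it is equivalent to total reality of $V_p$.

\begin{lemma}\label{lem:point}
Let $\mathcal K\subset\C^n$ be compact and convex, let $a$ be an interior point, and let $F$ be holomorphic near $\mathcal K$ with $F(a)\ne0$. There is a complex extreme point $p\in\partial\mathcal K$ such that $|F(p)|>|F(a)|/2$ and $V_p^\perp$ spans $\C^n$ over $\C$.
\end{lemma}

\begin{proof}
Assume that $a=0$. Let $S$ be a large sphere about $0$ enclosing $\mathcal K$. For $y\in S$, let $p(y)$ be the nearest point of $\mathcal K$ and put $\nu(y)=y-p(y)$. The map $\Psi=(p,\nu)$ is Lipschitz, and $\ip{\nu}{p}\ge c>0$ on its image. Consider the Cauchy--Fantappi\`e form
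\[
 \omega=\ell_\nu(p)^{-n}\,\omega'\wedge dp_1\wedge\dots\wedge dp_n,\qquad
 \omega'=\sum_j(-1)^{j-1}\overline{\nu_j}\bigwedge_{i\ne j}d\overline{\nu_i}.
\]
For each $m\ge1$, the form $F(p)^m\omega$ is closed where it is defined. For small $\varepsilon$, the straight homotopies from $(p,\nu)$ to $(p,y)$ and from $(p,y)$ to $(\varepsilon y,y)$ stay in $\{p\in\mathcal K,\ \ip{\nu}{p}>0\}$. Stokes' theorem for Lipschitz maps and the Bochner--Martinelli formula give
\[
 \int_SF(p)^m\,\Psi^*\omega=c_nF(0)^m,\qquad c_n\ne0 .
\]
The density $\Psi^*\omega$ is bounded. Letting $m\to\infty$, we find a point $y$ of differentiability of $\Psi$ at which $\Psi^*\omega\ne0$ and $|F(p(y))|>|F(0)|/2$. Write $p=p(y)$ and $\nu=\nu(y)$.

If $\eta$ is an outward normal at $p$, the function $y'\mapsto\ip{\eta}{p(y')}$ has a maximum at $y$. So the image of $dp$ at $y$ lies in $V_p^\perp$. Since $dp_1\wedge\dots\wedge dp_n\ne0$ at $y$, this space spans $\C^n$ over $\C$.

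Suppose that $p+\zeta v\in\mathcal K$ for a unit vector $v$ and all small $\zeta\in\C$. Then $\ell_\nu(v)=0$. The function $y'\mapsto\ip{\nu(y')}{p+\zeta v-p(y')}$ is nonpositive and vanishes at $y$. Differentiating and using $\ip{\nu}{dp}=0$, we get $\ip{d\nu}{\zeta v}=0$ for all small $\zeta$. The form $\omega$ is unitarily invariant, so we may take $v$ to be the first basis vector. Then $\nu_1=0$ and $d\nu_1=0$ at $y$, whence $\Psi^*\omega'=0$ there. This contradiction shows that $p$ is complex extreme.
\end{proof}

\subsection{Accumulation of the thick part}

\begin{proposition}\label{prop:accumulate}
The Euclidean closure of $\Theta$ contains a point $p\in\partial\Omega$ for which $V_p^\perp$ spans $\C^n$ over $\C$.
\end{proposition}

\begin{proof}
Since $\Omega$ contains no complex line, we may choose affine coordinates in which $\operatorname{Re}z_j>0$ on $\Omega$ for all $j$. The function $F=\prod_j(1+z_j)^{-2}$ has no zeros on $\overline\Omega$ and satisfies $|F|\le(1+|z|^2)^{-1}$ there. Choose $b>|z_0|$ with $(1+b^2)^{-1}<|F(z_0)|/2$. Apply Lemma~\ref{lem:point} to $\mathcal K=\overline\Omega\cap\{|z|\le b\}$ and $a=z_0$. The resulting point has $|p|<b$. Thus $p\in\partial\Omega$, and $\mathcal K$ and $\overline\Omega$ have the same normals at $p$.

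Suppose that $p\notin\overline\Theta$. Choose $\varepsilon>0$ so that $\{|z-p|\le2\varepsilon\}$ misses $\Theta$ and lies in $\{|z|<b\}$. A complex extreme point of a bounded convex domain is a peak point; see \cite[Theorem~6]{NP03} and \cite[Section~6.2]{KLW}. So there is $G\in C(\mathcal K)$, holomorphic in the interior, with $G(p)=1$ and $|G|<1$ elsewhere. Choose $\theta\in(0,1)$ with $|G|\le\theta$ where $|z-p|\ge\varepsilon$. Let $\chi$ be a cutoff equal to $1$ for $|z-p|\le\varepsilon$ and supported in $\{|z-p|<2\varepsilon\}$.

By H\"ormander's theorem \cite[Theorem~4.4.2]{Hor90}, there are functions $v_m$ on $\Omega$ with
\[
 \bar\partial v_m=G^m\bar\partial\chi,\qquad
 \int_\Omega|v_m|^2(1+|z|^2)^{-2}\,d\lambda\le C\theta^{2m}.
\]
Hence $h_m=F(\chi G^m-v_m)$ is holomorphic, and
\begin{equation}\label{eq:hm}
 \|h_m-F\chi G^m\|_{L^2(\Omega)}\le C\theta^m .
\end{equation}
In particular $\|h_m\|_{L^2(\Theta)}\le C\theta^m$.

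For $0<\tau<1/2$, shrink $\mathcal K$ toward $z_0$ by the factor $1-\tau$. This removes volume at most $C\tau$. Integration along radial segments shows that the smaller body lies in $B(z_0,C\log(1/\tau))$. Therefore $\lambda(\mathcal K\setminus B(z_0,R))\le Ce^{-cR}$, and
\[
 \|h_m\|_{L^2(\Omega\setminus B(z_0,R))}\le Ce^{-cR}+C\theta^m .
\]
Theorem~\ref{thm:sampling} now gives $\|h_m\|_{L^2(\Omega)}\le Ce^{-cR}+Ce^{CR}\theta^m$. Take $R=\kappa m$, with $\kappa>0$ so small that $e^{C\kappa}\theta<1$. By~\eqref{eq:hm}, the norm of $F\chi G^m$ decays exponentially in $m$. But its $m$-th root tends to $1$, because $G$ is continuous, $G(p)=1$ and $F(p)\ne0$. This contradiction proves that $p\in\overline\Theta$.
\end{proof}

\subsection{Rescaling}

The following argument adapts \cite[Lemmas~7.3--7.4]{KLW} to a sequence that need not be an orbit.

\begin{lemma}\label{lem:line}
Let $z_j\in\Omega$ converge to $p\in\partial\Omega$, where $V_p^\perp$ spans $\C^n$ over $\C$. Let $A_j\Omega\to\Omega_\infty$ be a Frankel limit with $A_jz_j=0$. Then $\Omega_\infty+\R w=\Omega_\infty$ for some $w\ne0$.
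\end{lemma}

\begin{proof}
Let $\delta_j$ be the Euclidean distance from $z_j$ to $\partial\Omega$, and let $\nu_j$ be the outward unit normal at a nearest boundary point. After passing to a subsequence, $\nu_j$ tends to a unit normal $\nu$ at $p$. Choose $v\in V_p^\perp$ with $\ell_\nu(v)\ne0$.

Fix $T>0$. We claim that $z_j+t\delta_jv\in\Omega$ for $|t|\le T$ and large $j$. Otherwise, along a subsequence, $z_j+t_j\delta_jv\in\partial\Omega$ with $|t_j|\le T$. Let $\eta_j$ be an outward unit normal there. The corresponding supporting hyperplane has distance at least $\delta_j$ from $z_j$, so $t_j\ip{\eta_j}{v}\ge1$. But every limit of $\eta_j$ is normal at $p$, and hence orthogonal to $v$. This proves the claim.

Comparison with a supporting half-space and with an inscribed ball gives
\[
 \tfrac12|\ell_{\nu_j}(v)|\le k_\Omega(z_j;\delta_jv)\le|v| .
\]
So a subsequence of $dA_j(\delta_jv)$ converges to a vector $w\ne0$. By the claim, $\R w\subset\overline{\Omega_\infty}$. A convex domain whose closure contains a line is invariant under translations along that line.
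\end{proof}

\section{Proofs of Theorems~\ref{thm:teich} and~\ref{thm:general}}\label{sec:proofs}

\subsection{A one-parameter group of quasi-isometries}

\begin{proof}[Proof of Theorem~\ref{thm:general}(1)]
Take $z_j\in\Theta$ converging to the point of Proposition~\ref{prop:accumulate}. There are $\gamma_j\in\Gamma$ with $d_\Omega(z_j,f(\gamma_jo))\le C$. Let $A_j\Omega\to\Omega_\infty$ be as in Lemma~\ref{lem:line}. The maps
\[
 A_j\circ f\circ\gamma_j:U\longrightarrow A_j\Omega
\]
are Lipschitz quasi-isometries with uniform constants, and they send $o$ to a bounded distance from $0$. The Kobayashi distances converge locally uniformly, and balls are connected. So each ball of fixed radius about $0$ in $A_j\Omega$ eventually lies in a fixed compact subset of $\Omega_\infty$. By Arzel\`a--Ascoli, a subsequence converges to a quasi-isometry $U\to\Omega_\infty$.

Lemma~\ref{lem:line} gives automorphisms $T_t(z)=z+tw$ of $\Omega_\infty$. Since $\Omega_\infty$ contains no complex line, some boundary point $q$ has an outward normal $\eta$ with $\ell_\eta(w)\ne0$. The functional $\ell_\eta$ maps $\Omega_\infty$ into a half-plane whose boundary contains $\ell_\eta(q)$. For $t\ne0$ it follows that $d_{\Omega_\infty}(z,T_tz)\to\infty$ as $z\to q$. Thus $t\mapsto T_t$ embeds $\R$ in $\QI(\Omega_\infty)\cong\QI(U)$.
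\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:teich}]
The space $\T_{g,m}$ is an HHR domain by the Bers embedding~\cite{LSY04,Yeu09}. Its metric balls are contractible by Teichm\"uller's theorem. The mapping class group is virtually torsion-free. In the plumbing coordinates of the Deligne--Mumford compactification, the Teichm\"uller metric is bi-Lipschitz to~\eqref{eq:model}~\cite{McM00,LSY04}. (The punctured case of this estimate reduces to the closed case by the isometric embedding associated with a Galois cover branched at all punctures.) So moduli space is of Poincar\'e type.

If $\T_{g,m}$ were quasi-isometric to a convex domain, then $\QI(\T_{g,m})$ would be uncountable by Theorem~\ref{thm:general}(1). However, for $3g-3+m\ge2$, every quasi-isometry of $\T_{g,m}$ is at bounded distance from an isometry; see \cite[Theorem~1.1]{EMR18} or~\cite{Bow16}. The isometry group agrees with the mapping class group up to finite index and finite kernel, so it is countable. This is a contradiction.
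\end{proof}

\subsection{The coarse product decomposition}

\begin{proof}[Proof of Theorem~\ref{thm:general}(2)]
Apply Lemma~\ref{lem:smooth} to the quasi-isometry $U\to\Omega_\infty$, and set $\phi_t=\psi\circ T_t\circ f$. These are quasi-isometries of $U$ with uniform constants, and $(t,x)\mapsto\phi_t(x)$ is continuous. The maps $\phi_{-t}\phi_t$ are uniformly close to the identity, and the orbit $\{\phi_t(o)\}$ is unbounded.

Suppose first that $\rho(\phi_{t_j}(\gamma_jo))\to\infty$ for some $t_j\in\R$ and $\gamma_j\in\Gamma$. Put $x_j=\phi_{t_j}(\gamma_jo)$. A diagonal limit of the pointed quasi-isometries $\phi_{t_j}\gamma_j:(U,o)\to(U,x_j)$ is a quasi-isometry from $U$ to a limit in Lemma~\ref{lem:cusp}(4). This is the desired conclusion.

It remains to exclude the possibility that $\rho$ is bounded on $\bigcup_t\phi_t(\Gamma o)$. Assume that it is. If $\rho(\phi_t(x))\le s$, then $\phi_t(x)$ is at bounded distance from $\Gamma o$, and applying $\phi_{-t}$ bounds $\rho(x)$. So for every $s$ there is $s'$ such that
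\begin{equation}\label{eq:stay}
 \rho(x)\ge s'\quad\Longrightarrow\quad\rho(\phi_t(x))>s\ \text{ for all }t .
\end{equation}

\smallskip
\underline{A cycle in the thick part.}
Take a small torus $\{|z_1|=\dots=|z_n|=\varepsilon\}$ in a chart where $n$ branches meet. Its fundamental group injects into $\Gamma$. Indeed, a nontrivial kernel would give unit balls in $U$ of arbitrarily small volume as all $y_i\to\infty$. The torus thus lifts to a proper map $\R^n\to U$, equivariant under a subgroup $A\cong\Z^n$ of $\Gamma$. Let $L$ be the resulting locally finite cycle, and choose $s$ with $L\subset\{\rho\le s\}$.

Choose $s'>\max(s,s_0)$ as in~\eqref{eq:stay}. Enlarge it so that the bounded homotopy from the identity to $\phi_0$ also keeps $\{\rho\ge s'\}$ inside $\{\rho>s\}$. The manifold with boundary $N'=\{\rho\le s'\}$ is an equivariant deformation retract of $U$, with compact quotient. It is therefore properly and equivariantly homotopy equivalent to a contractible $n$-dimensional complex $Z$.

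The image of $L$ is represented by an $A$-invariant cellular cycle in $Z$ that descends to a generator of $H_n(A\quot Z)\cong\Z$. This cycle is nonzero, and $Z$ has no $(n+1)$-cells. Hence $L$ is nonzero in the rational locally finite homology of $N'$. By Poincar\'e--Lefschetz duality, there is a compact $n$-chain $\Sigma$ with boundary in $\{\rho=s'\}$ and intersection number $\Sigma\cdot L\ne0$.

\smallskip
\underline{The orbit is bounded.}
Fix $\gamma\in\Gamma$. By the choice of $s'$, the boundary of $\gamma\Sigma$ avoids $\gamma L$ throughout the homotopy from the identity to $\phi_t$. Thus $\phi_t(\gamma\Sigma)$ meets $\gamma L$ for every $t$. The diameter of $\phi_t(\gamma\Sigma\cup\{o\})$ is bounded independently of $t$. So the orbit $\{\phi_t(o)\}$ lies in a bounded neighborhood of $\gamma Ao$.

We have $b_n^{(2)}(\Gamma)>0$ by \cite[Proposition~2.3]{KLW}. On the other hand, if all finite intersections of conjugates of a subgroup are infinite and amenable, then all $L^2$-Betti numbers of the ambient group vanish~\cite{BFS14}. Hence $\bigcap_{i=1}^l\gamma_iA\gamma_i^{-1}$ is trivial for some $\gamma_1,\dots,\gamma_l$. In a proper action, any intersection of bounded neighborhoods of the sets $\gamma_iAo$ lies in a bounded neighborhood of an orbit of this intersection group. It follows that $\{\phi_t(o)\}$ is bounded, a contradiction.
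\end{proof}

\section{Bers--Griffiths domains and proof of Theorem~\ref{thm:griffiths}}\label{sec:griffiths}

Let $M\to C$ have fibers of type $(g,m)$ with $m\ge1$, and let $C$ be noncompact. Put $U=\widetilde M$ and $\Gamma=\pi_1(M)$. There is an exact sequence
\[
 1\longrightarrow\Phi\longrightarrow\Gamma\longrightarrow\pi_1(C)\longrightarrow1,
\]
in which the fiber group $\Phi$ and the group $\pi_1(C)$ are nonabelian free groups of finite rank.

\subsection{Verification of the hypotheses}

\begin{lemma}\label{lem:hyp}
After a finite unramified base change, $U$ and $M$ satisfy the geometric and topological hypotheses of Theorem~\ref{thm:general}(2). Every limit in Lemma~\ref{lem:cusp}(4) is then quasi-isometric to $\D\times\D$.
\end{lemma}

\begin{proof}
The domain $U$ is HHR by \cite[Theorem~8.1]{KLW}. Since the base and the fibers have the homotopy type of finite graphs, $M$ has the homotopy type of a finite $2$-complex.

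\smallskip
\underline{Uniform contractibility.}
Fix $p\in U$. By \cite[Lemma~8.3]{KLW}, we may write $U=\{(z,w):z\in\D,\ w\in U_z\}$ with $p=(0,0)$ and $U_0=\D$, where the exteriors of the Jordan domains $U_z$ move holomorphically. S\l odkowski's theorem~\cite{Slo91} extends this motion to a holomorphic motion $\sigma_z$ of the sphere, with $\sigma_z(\D)=U_z$.

Each map $z\mapsto(z,\sigma_z(v))$, $v\in\D$, is a holomorphic section. Contracting radially along these sections moves $B(p,R)$ into the central fiber, within $B(p,2R)$. For $|\zeta|=1$, the holomorphic function
\[
 (z,w)\longmapsto\frac{w-\sigma_z(\zeta)}{\sigma_z(-\zeta)-\sigma_z(\zeta)}
\]
omits $0$ and $1$ on $U$, and equals $1/2$ at $p$. Since $\C\setminus\{0,1\}$ is complete hyperbolic, every $(0,v)\in B(p,2R)$ satisfies $|v-\zeta|\ge c(R)>0$ for all such $\zeta$. The radial contraction of $\{|v|\le1-c(R)\}$ therefore stays in a ball whose radius depends only on $R$.

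\smallskip
\underline{The compactification.}
After a finite unramified base change, the family extends to a family $\overline M\to\overline C$ of stable $m$-pointed curves. Let $D$ be the union of the sections and the fibers over $\overline C\setminus C$. At a node $xy=t^k$ we use the orbifold chart $x=u^k$, $y=v^k$, $t=uv$. Then $D$ has normal crossings, and two branches meet wherever a section crosses one of these fibers.

The Schwarz lemma bounds the Kobayashi metric above by a multiple of~\eqref{eq:model}. For the lower bound, use the maps from $\overline M$ to $\overline C$ and to the universal curve $\overline{\mathcal M}_{g,m+1}$. At a node, $x$ and $y$ are pullbacks of boundary coordinates of the universal curve. Elsewhere, a base coordinate and a fiber coordinate form a chart. The fiber coordinate is pulled back from the universal curve, and is a boundary coordinate at a section. The Kobayashi metrics of $C$ and of the moduli orbifold are locally bi-Lipschitz to~\eqref{eq:model}. The distance-decreasing property now gives the lower bound, so $M$ is of Poincar\'e type.

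Each one-dimensional stratum of $D$ is a copy of $C$ or a component of a stable curve with its special points removed. It is a finite-type hyperbolic curve, along which $\overline M$ is smooth. The last assertion follows from Lemma~\ref{lem:cusp}.
\end{proof}

\subsection{From a coarse product to the bidisk}

\begin{proof}[Proof of Theorem~\ref{thm:griffiths}]
The proof of Theorem~\ref{thm:general}(2) shows that $U$ is quasi-isometric to one of its cusp limits. By Lemma~\ref{lem:hyp}, it is quasi-isometric to $\D^2$.

Thus $\Gamma$ quasi-acts on $\D^2$ with uniform constants. By~\cite{KL97}, quasi-isometries of $\D^2$ are uniformly close to product maps, up to interchanging the factors. A finite-index subgroup $\Gamma'$ therefore acts on each boundary circle as a uniformly quasisymmetric group. Every such group is quasisymmetrically conjugate to a M\"obius group~\cite{Mar06}. Extending the conjugacies to the disks gives an action of $\Gamma'$ on $\D^2$ through $\mathrm{PSL}_2(\R)^2$, together with a coarsely equivariant quasi-isometry $F:\D^2\to U$.

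This action is proper, and it is free because $\Gamma'$ is torsion-free. After a bounded modification, defined first on a Borel fundamental domain, $F$ is measurable and exactly equivariant. Compute the measure of $\Gamma'\quot\{(y,x):d(F(y),x)<1\}$ in two ways:
\[
 \int_{\Gamma'\quot\D^2}\Vol B(F(y),1)\,dy=\int_{\Gamma'\quot U}\Vol F^{-1}(B(x,1))\,dx .
\]
The left integrand is bounded below and the right integrand is bounded above. Hence $\Gamma'$ is a lattice in $\mathrm{PSL}_2(\R)^2$.

The normal subgroup $\Phi\cap\Gamma'$ is infinite and has infinite index. By the Margulis normal subgroup theorem~\cite{Marg91}, the lattice is reducible. So we may assume that $\Gamma'=\Gamma_1\times\Gamma_2$, with each $\Gamma_i$ a Fuchsian lattice. The free group $\Phi'=\Phi\cap\Gamma'$ contains no $\Z^2$, so it meets one factor trivially, say $\Gamma_2$. Both subgroups are normal, so they commute. Since $\Gamma_2$ has trivial center, $\Phi'\subset\Gamma_1$. The product $(\Gamma_1/\Phi')\times\Gamma_2$ embeds in the free group $\pi_1(C)$, which forces $\Phi'=\Gamma_1$.

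Thus $\Gamma_2$ maps onto a finite-index subgroup of $\pi_1(C)$ and centralizes a finite-index subgroup of $\Phi$. Roots in a free group are unique, so $\Gamma_2$ centralizes $\Phi$. The monodromy of the family is therefore finite. The classifying map $\D\to\T_{g,m}$ descends to a finite cover of $C$. In the Bers embedding it is a bounded holomorphic map on a finite-type curve, so it is constant. The family over $\D$ is then a product, and $U\cong\D\times\D$.
\end{proof}

\end{document}
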